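# The smoothness threshold for Gaussian equivalence of ergodic diffusion processes

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\{X_t,\,0\le t\le T\}$ be a continuously observed solution of the $d$-dimensional equation

$$\mathrm dX_t=S(X_t)\,\mathrm dt+\sigma(X_t)\,\mathrm dW_t,\qquad X_0=x. \tag{1}$$

The matrix $\sigma$ is given. The trend $S$ has Hölder smoothness $\beta>0$ and is unknown on the cube $Q=[0,1]^d$. Outside $Q$ it is known and makes the process ergodic, with invariant density $f_S$.

We ask when this experiment is asymptotically equivalent, in the sense of Le Cam and as $T\to\infty$, to the observation of

$$\mathrm dY(y)=S(y)\,\mathrm dy+\frac{\sigma(y)}{\sqrt{Tw(y)}}\,\mathrm dB(y),\qquad y\in Q, \tag{2}$$

where $\mathrm dB$ is $\mathbf R^d$-valued Gaussian white noise and the weight $w$ approximates $f_S$. Equivalence transfers all asymptotic risk statements for bounded losses from one model to the other.

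For regression, such results go back to Brown and Low [2], and the critical smoothness is $d/2$ (Brown and Zhang [3], Reiß [13]). Dalalyan and Reiß [4] treated scalar ergodic diffusions by means of local time. For $d\ge2$, unit diffusion matrix and gradient trends, they proved in [5] equivalence on neighbourhoods of the size of the estimation error, provided that

$$\beta>\tfrac12\Big(d-1+\sqrt{2(d-1)^2-1}\Big).$$

This bound grows like $1.21\,d$, and the case of lower smoothness was left open. Later work on the multidimensional model, such as Strauch [14] and Nickl and Ray [10], solves particular inference problems directly. To our knowledge the bound has not been improved.

We prove that equivalence holds **if and only if**

$$\beta>d/2-1. \tag{3}$$

Thus a diffusion needs one derivative less than a regression, and in the plane any positive smoothness is enough. The result is both local and global. The trend need not be a gradient, and $\sigma$ need not be constant.

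The method comes from Kutoyants and Yoshida [9]. To estimate one moment of a scalar diffusion, they write the error of the empirical moment as a stochastic integral plus a boundary term, and they improve the moment estimator by a one-step correction. We apply their representation to the entries of an observed information matrix of growing dimension. This allows us to construct a one-step correction of the whole trend which is Gaussian up to a vanishing error in total variation.

Section 2 contains the bounds for empirical moments. In Section 3 we show that (3) is necessary. Section 4 constructs the one-step statistic and proves local equivalence. In Section 5, preliminary moment estimators remove the localization.

## 2. Empirical moments

For $\alpha>0$, let $C^\alpha$ be the space of functions with bounded derivatives up to order $k=\lceil\alpha\rceil-1$, those of order $k$ being Hölder continuous with exponent $\alpha-k$. The norms $\|\cdot\|_p$ are taken over $Q$. The following conditions are in force throughout.

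*Condition A1.* The matrix $\sigma$ is smooth, it is bounded together with all its derivatives, and $\sigma^{-1}$ is bounded.

*Condition A2.* The trend belongs to

$$\Sigma=\{S:\ S=S_*\text{ outside }Q,\ \|S-S_*\|_{C^\beta(\mathbf R^d)}\le L\},$$

where $L>0$, and $S_*$ is a fixed function, locally of class $C^\beta$, with $x\cdot S_*(x)\le C-c|x|^2$.

Positive constants $c,C$ may change from line to line. They are uniform in $T$, in $S\in\Sigma$ and in initial points from a bounded set.

Write $\mathcal L_S$, $P_t$ and $p_t$ for the generator, the semigroup and the transition density. We use the following standard estimates, in which the constants do not depend on $x\in\mathbf R^d$:

$$p_t(x,y)\le C(1+t^{-d/2}),\qquad y\in Q, \tag{4}$$

$$\int|p_t(x,y)-f_S(y)|\,\mathrm dy\le C(1+|x|^2)e^{-ct},\qquad \sup_t\mathbf E_S|X_t|^p\le C_p(1+|x|^p), \tag{5}$$

$$c\le f_S\le C\ \text{ on any fixed ball},\qquad \|f_S\|_{C^\alpha(Q)}\le C_\alpha\quad(\alpha<\beta+1). \tag{6}$$

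Here (4) is the local $L^1$–$L^\infty$ estimate for the forward equation, and (6) follows from the Harnack and Schauder estimates; see Bogachev et al. [1]. The bounds (5) follow from Itô's formula and Harris' theorem with Lyapunov function $1+|x|^2$ (Hairer and Mattingly [8]). The parabolic Harnack inequality supplies a minorization that is uniform in $S$.

Let $F$ be bounded, measurable and zero outside $Q$, and put $\vartheta_S(F)=\int Ff_S$. Fix $q>\max(1,d/2)$. By (4) and (5),

$$\begin{aligned}|P_tF(x)|&\le Ct^{-d/(2q)}\|F\|_q,&&t\le1,\\ |P_tF(x)-\vartheta_S(F)|&\le C\|F\|_1(1+|x|^2)e^{-ct},&&t\ge1.\end{aligned} \tag{7}$$

Hence $u=\int_0^\infty(P_tF-\vartheta_S(F))\,\mathrm dt$ satisfies $|u(x)|\le C\|F\|_q(1+|x|^2)$. This function belongs to $W^{2,p}_{\rm loc}$ for all $p<\infty$ and solves $\mathcal L_Su=\vartheta_S(F)-F$ (Pardoux and Veretennikov [12]). The Itô–Krylov formula gives the analogue of formula (11) of [9]:

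$$\int_a^b\big(F(X_t)-\vartheta_S(F)\big)\,\mathrm dt=u(X_a)-u(X_b)+\int_a^b(\sigma^\top\nabla u)(X_t)\cdot\mathrm dW_t. \tag{8}$$

**Lemma 1.** *For every $p\ge2$ and every interval $I\subset[0,\infty)$ of length $\tau\ge1$,*

$$\bigg(\mathbf E_S\Big|\frac1\tau\int_IF(X_t)\,\mathrm dt-\vartheta_S(F)\Big|^p\bigg)^{1/p}\le C_{p,q}\bigg(\sqrt{\frac{\|F\|_1\|F\|_q}{\tau}}+\frac{\|F\|_q}{\tau}\bigg).$$

**Proof.** First let $F=\chi_Q$. By (8) and (5), the increments of the stochastic integral over intervals of length at most one are bounded in $L^p$. Burkholder's inequality then gives the bound $C\tau^{-1/2}$.

For general $F$ we have $|\vartheta_S(F)|\le C\|F\|_1\le C\|F\|_q$. After subtracting a multiple of $\chi_Q$, we may therefore assume that $\vartheta_S(F)=0$.

By (7), $|\int_0^tP_vF(x)\,\mathrm dv|\le C\|F\|_q$ for all $t$ and all $x\in Q$. The strong Markov property at the entrance time of $Q$ extends this to every $x$. Thus $|u|\le C\|F\|_q$ on $\mathbf R^d$.

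Put $\Gamma_\tau=\int_0^\tau|\sigma^\top\nabla u|^2(X_t)\,\mathrm dt$. Since $|\sigma^\top\nabla u|^2=\mathcal L_S(u^2)+2uF$, Itô's formula and (4) show that, for every initial point in $\mathbf R^d$,

$$\mathbf E_S\Gamma_\tau\le C\|F\|_q^2+C\|F\|_q\,\mathbf E_S\int_0^\tau|F(X_t)|\,\mathrm dt\le C\|F\|_q\big(\|F\|_q+\tau\|F\|_1\big)=:K.$$

Writing $\Gamma_\tau^k$ as an integral over ordered times and using the Markov property, we get $\mathbf E_S\Gamma_\tau^k\le k!K^k$. The same bound holds on any shifted interval. It remains to apply the Burkholder–Davis–Gundy inequality in (8). $\square$

**Remark 1.** For $d\ge2$, the occupation time of a cube of side $1/m$ thus has relative error at most about $(m^{d-2}/\tau)^{1/2}$, whenever this is small. For $\tau$ independent points the error is $(m^d/\tau)^{1/2}$. This gain was already observed and used in [5], and it is the origin of the index in (3).

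The same Poisson equation controls the dependence of $f_S$ on $S$. Put

$$\|h\|_*=\sup\Big\{\int_Qh\cdot v:\ \|v\|_1+\|\nabla v\|_1\le1\Big\}.$$

**Lemma 2.** *For every $\varepsilon\in(0,1)$ and $S,S'\in\Sigma$,*

$$\|f_S-f_{S'}\|_\infty\le C_\varepsilon\|S-S'\|_*^{1-\varepsilon}.$$

**Proof.** Let $F$ and $u$ be as above. The function

$$\mathcal L_{S'}u=\vartheta_S(F)-F+(S'-S)\cdot\nabla u$$

is bounded, and $u$ has at most quadratic growth. Itô's formula for the stationary process with trend $S'$ therefore gives $\int(\mathcal L_{S'}u)f_{S'}=0$, that is,

$$\int F(f_{S'}-f_S)=\int_Q(S'-S)\cdot\nabla u\,f_{S'}. \tag{9}$$

Let $p,p'\in(1,\infty)$ be conjugate exponents. The $L^{p'}$ norm of $u$ on a fixed ball is at most $C\|F\|_{p'}$. To see this, use (6) and the contractivity of $P_t$ in $L^{p'}(f_S)$ for $t\le1$, and (7) for $t\ge1$. The interior elliptic estimate now gives $\|u\|_{W^{2,p'}(Q)}\le C\|F\|_{p'}$.

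The densities are bounded in $C^1(Q)$, so (9) and duality imply $\|f_S-f_{S'}\|_p\le C\|S-S'\|_*$. On a bounded subset of $C^1(Q)$ we have $\|g\|_\infty\le C\|g\|_p^{p/(p+d)}$. Take $p$ large. $\square$

## 3. Lower bound

Denote by $\mathcal E_T$ the experiment (1) and by $\mathcal G_T(w)$ the experiment (2). A weight $w$ is always measurable and bounded away from zero and infinity.

**Definition 1.** *For experiments $\mathcal E=(\mathbf P_S)$ and $\mathcal G=(\mathbf Q_S)$ with a common parameter set, put*

$$\delta(\mathcal E,\mathcal G)=\inf_K\sup_S\|K\mathbf P_S-\mathbf Q_S\|_{\rm TV},\qquad \Delta(\mathcal E,\mathcal G)=\max\{\delta(\mathcal E,\mathcal G),\delta(\mathcal G,\mathcal E)\},$$

*where $K$ runs over Markov kernels and $\|\cdot\|_{\rm TV}$ is the supremum over events. Asymptotic equivalence means that $\Delta\to0$.*

As in [5], we localize both the trend and the invariant density:

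$$U(S_0,r,\gamma)=\{S\in\Sigma:\ \|S-S_0\|_\infty\le r,\ \|f_S-f_{S_0}\|_\infty\le\gamma\}.$$

When (3) fails, equivalence fails even on neighbourhoods of parametric size, whatever weight is chosen.

**Theorem 1.** *Let $0<\beta\le d/2-1$, and let $S_0\in\Sigma$ satisfy $\|S_0-S_*\|_{C^\beta}<L$. Then, for every weight $w$ and with parameter set $U(S_0,T^{-1/2},T^{-1/2})$,*

$$\liminf_{T\to\infty}\delta(\mathcal E_T,\mathcal G_T(w))>0.$$

**Proof.** In the spirit of Brown and Zhang [3], we compare the Bayes risks for guessing many weak signals.

Fix $\rho\in(0,1)$, to be chosen later. Put $m=\lceil(T/\rho)^{1/(d-2)}\rceil$, and divide $Q$ into $N=m^d$ cubes $y_i+m^{-1}Q$. Take a nonzero $\varphi\in C_c^\infty((0,1)^d)$ with $|\nabla\varphi|\le1$, and set

$$h_i(y)=\frac\lambda{\sqrt T}(\nabla\varphi)(m(y-y_i)),\qquad S_\theta=S_0+\sum_{i=1}^N\theta_ih_i,\qquad\theta\in\{-1,1\}^N.$$

Since $\beta\le(d-2)/2$,

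$$\|S_\theta-S_0\|_{C^\beta}\le C\lambda T^{-1/2}m^\beta\le C\lambda\rho^{-1/2}.$$

Choose $\lambda=\lambda(\rho)\in(0,1]$, independent of $T$, so that all $S_\theta$ lie in $\Sigma$. Integration by parts gives $\|S_\theta-S_0\|_*\le CT^{-1/2}m^{-1}$. By Lemma 2, all $S_\theta$ belong to the stated neighbourhood for large $T$.

Let $\theta$ be uniformly distributed. Call a decision $\hat\theta\in\{-1,1\}^N$ successful if

$$R=N^{-1/2}\sum_i\theta_i\hat\theta_i>0.$$

The constants below do not depend on $\rho$ or $\lambda$.

The Gaussian experiment provides statistics which, given $\theta$, are independent with laws $\mathcal N(\theta_is_i,1)$. Here $s_i^2=T\int w|\sigma^{-1}h_i|^2$ lies between $c\lambda^2/N$ and $C\lambda^2/N$. Let the $\hat\theta_i$ be their signs. The products $\theta_i\hat\theta_i$ are independent with means $2\Phi(s_i)-1$, where $\Phi$ is the standard normal distribution function. The central limit theorem yields

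$$\liminf_{T\to\infty}\mathbf P(R>0)\ge\tfrac12+c_1\lambda. \tag{10}$$

In the diffusion experiment, put

$$W^0_t=\int_0^t\sigma^{-1}(X_v)\big(\mathrm dX_v-S_0(X_v)\,\mathrm dv\big). \tag{11}$$

The $h_i$ have disjoint supports, so the likelihood ratio with respect to $S_0$ is $\prod_i\exp(\theta_iM_i-\Gamma_i/2)$, where

$$M_i=\int_0^T(\sigma^{-1}h_i)(X_t)\cdot\mathrm dW_t^0,\qquad\Gamma_i=\int_0^T|\sigma^{-1}h_i|^2(X_t)\,\mathrm dt.$$

Given the path, the $\theta_i$ are therefore independent with means $\tanh M_i$.

Put $\bar M=N^{-1/2}\sum_i|M_i|$, and consider any decision, possibly randomized. Given the path and the decision, the mean of $R$ is at most $\bar M$. If $\bar M\le1$, its variance is at least $1-N^{-1/2}\ge1/2$. The Berry–Esseen inequality gives

$$\mathbf P(R>0\mid X,\hat\theta)\le\tfrac12+\bar M+CN^{-1/2}, \tag{12}$$

and this is trivially true also when $\bar M>1$.

Let $\nu$ be the number of cubes visited before time $T$. Start a piece of the path at its first visit to $Q$, end it when the displacement reaches $1/m$, and repeat from that time on. Each piece meets at most $4^d$ cubes. Conditionally on the past, it lasts at least $cm^{-2}$ with probability at least $1/2$, because the coefficients are bounded near $Q$. Summing the durations truncated at $cm^{-2}$, we see that the expected number of pieces started before $T$ is at most $C(1+Tm^2)$. Hence $\mathbf E\nu\le C\rho N$.

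Under $S_\theta$, the variable $M_i-\theta_i\Gamma_i$ has second moment $\mathbf E\Gamma_i$, and it vanishes unless the $i$th cube is visited. Also $\sum_i\Gamma_i\le C\lambda^2$. By the Cauchy–Schwarz inequality,

$$\mathbf E\bar M\le CN^{-1/2}\big(\lambda\sqrt{\mathbf E\nu}+\lambda^2\big)\le C_1\lambda\sqrt\rho+o(1).$$

Choose $\rho$ so that $C_1\sqrt\rho\le c_1/2$. A kernel with error $\delta$ reproduces the Gaussian success probability up to $\delta$. Thus (10) and (12) give $\liminf\delta(\mathcal E_T,\mathcal G_T(w))\ge c_1\lambda/2$. $\square$

The perturbations in this proof are gradients, so the conclusion also holds within the class of gradient trends.

## 4. Local equivalence

**Theorem 2.** *Let $\beta>\max(0,d/2-1)$. Suppose that, for some $\varepsilon\in(0,1/2)$ and all large $T$,*

$$\max\big\{r_T,\ \gamma_T,\ \sqrt T\,r_T\gamma_T\big\}\le T^{-\varepsilon}. \tag{13}$$

*Then, with parameter set $U(S_0,r_T,\gamma_T)$,*

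$$\Delta\big(\mathcal E_T,\mathcal G_T(f_{S_0})\big)\to0,$$

*uniformly in $S_0\in\Sigma$ and in initial points from a bounded set.*

The usual one-step correction is based on the score $\int_0^Th(X_t)\cdot\mathrm dW_t^0$, whose quadratic variation is random. We divide the observation time into blocks of lengths $T/2,T/4,\dots$. After each block we change the integrand to compensate for the error in the information collected so far. In the end the quadratic variation is deterministic for all $h$ at once.

Completing a quadratic variation by independent noise is an idea used in [4, 5]. Predictable weights that stabilize the variance of a scalar statistic appear in Hadad et al. [7].

### 4.1. A triangular square root

The compensation must not charge the coarse components of $h$ with the larger errors made at fine scales. We ensure this by a triangular factorization. Empirical Gram–Schmidt orthogonalization plays a similar role for independent designs in Reiß [13].

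**Lemma 3.** *Let $1\le k\le n$, and let $V_k\supset\dots\supset V_n\supset V_{n+1}=\{0\}$ be Euclidean spaces with orthogonal projections $\Pi_j$. For every symmetric operator $E$ on $V_k$ with $\|E\|\le1/(8n^2)$, there is an operator $A$ on $V_k$, depending continuously on $E$, such that*

$$A^*A=\mathrm I+E,\qquad\|(A-\mathrm I)\Pi_j\|\le2n\|\Pi_jE\Pi_j\|,\quad k\le j\le n.$$

**Proof.** Put $\pi_j=\Pi_j-\Pi_{j+1}$ and

$$\mathcal T(M)=\sum_{j=k}^n\big(\Pi_{j+1}+\tfrac12\pi_j\big)M\pi_j.$$

For symmetric $M$,

$$\|\mathcal T(M)\|\le n\|M\|,\qquad\mathcal T(M)+\mathcal T(M)^*=M,\qquad\mathcal T(M)\Pi_j=\mathcal T(\Pi_jM\Pi_j).$$

The map $D\mapsto\mathcal T(E-D^*D)$ sends the ball $\|D\|\le1/(4n)$ into itself and has Lipschitz constant at most $1/2$ there. Let $D$ be its fixed point. Then $D+D^*=E-D^*D$, so $A=\mathrm I+D$ satisfies $A^*A=\mathrm I+E$. Moreover,

$$\|D\Pi_j\|\le n\|\Pi_jE\Pi_j\|+n\|D\Pi_j\|^2\le n\|\Pi_jE\Pi_j\|+\tfrac14\|D\Pi_j\|,$$

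which gives the second assertion. $\square$

### 4.2. The one-step statistic

Fix $s$ with $\max(0,d/2-1)<s<\beta$. Then choose $q>\max(1,d/2)$ with $d(1-1/q)\le2s$, and put $\eta=\varepsilon(1-s/\beta)$.

Let $\tau_k=2^{-k}T$, and let $n$ be the largest integer such that

$$\tau_n\ge T^\eta(1+T\gamma_T^2). \tag{14}$$

For large $T$ we have $1\le n\le\log_2T$. Divide $[0,T]$ into an initial interval $I_0$ of length $\tau_n$, followed by intervals $I_1,\dots,I_n$ of lengths $\tau_1,\dots,\tau_n$.

Let $H=L^2(Q,f_{S_0}\,\mathrm dy;\mathbf R^d)$, with norm $\|\cdot\|$. Its elements are extended by zero outside $Q$. For $1\le k\le n$, let $V_k\subset H$ consist of the trigonometric polynomials of period one whose degree in each variable is at most

$$m_k=\big\lfloor(T^{-\eta}\tau_k)^{1/(2s)}\big\rfloor.$$

Put $V_{n+1}=\{0\}$, and let $\Pi_k$ be the orthogonal projection of $H$ onto $V_k$.

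Define the running information operator of the $k$th block by

$$\langle v,G_k(t)v\rangle=\frac1{\tau_k}\int_{I_k\cap[0,t]}|v(X_a)|^2\,\mathrm da,\qquad v\in V_k.$$

Let $J_k$ be the part of $I_k$ before $\|G_k(t)\|$ first reaches $3/2$, and let $G_k$ be the value of $G_k(t)$ at the end of $J_k$. Choose $A_k$ with

$$A_k^*A_k=2\mathrm I-G_k. \tag{15}$$

We use Lemma 3 with $E=\mathrm I-G_k$ when it applies, and the positive square root otherwise.

For $h\in H$, set $g_1=\Pi_1h$, $v_0=h-g_1$, and

$$g_{k+1}=\Pi_{k+1}A_kg_k,\qquad v_k=A_kg_k-g_{k+1},\qquad1\le k\le n.$$

All these elements are linear in $h$, and $g_k$ is known at the beginning of $I_k$. By (15) and $\tau_{k-1}=2\tau_k$,

$$\tau_{k-1}\|g_k\|^2=\int_{J_k}|g_k(X_t)|^2\,\mathrm dt+\tau_k\|v_k\|^2+\tau_k\|g_{k+1}\|^2.$$

Let $\psi_t(h)=g_k(X_t)$ for $t\in J_k$, $1\le k\le n$, and $\psi_t(h)=0$ at all other times. Since $g_{n+1}=0$, summation gives, on every path,

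$$\int_0^T|\psi_t(h)|^2\,\mathrm dt+\sum_{k=0}^n\tau_k\|v_k\|^2=T\|h\|^2. \tag{16}$$

Add to the observations independent isonormal Gaussian processes $\xi_0,\dots,\xi_n$ on $H$, independent of $X$. They carry no information about $S$, and we keep the notation $\mathbf P_S$ for the joint law. With $W^0$ as in (11), define

$$Z(h)=\int_0^T\psi_t(h)\cdot\mathrm dW^0_t+\sum_{k=0}^n\sqrt{\tau_k}\,\xi_k(v_k). \tag{17}$$

We identify $Z$ with the sequence of its values on an orthonormal basis of $H$. The one-step estimator is the generalized function $S_0+T^{-1}\sigma Z$.

**Proof of Theorem 2.** *Step 1: an exactly Gaussian experiment.* Under $\mathbf P_{S_0}$, the process $W^0$ is a Wiener process. Integrating first over the $\xi_k$, and then using (16) and Novikov's criterion, we obtain

$$\mathbf E_{S_0}\exp\big\{Z(h)-\tfrac T2\|h\|^2\big\}=1,\qquad h\in H.$$

As $Z$ is linear, it is a centred Gaussian process with covariance $T\langle\cdot,\cdot\rangle$ under $\mathbf P_{S_0}$.

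From now on let $S\in U(S_0,r_T,\gamma_T)$ and $h=\sigma^{-1}(S-S_0)$. Define

$$\mathrm d\tilde{\mathbf P}_S=\exp\big\{Z(h)-\tfrac T2\|h\|^2\big\}\,\mathrm d\mathbf P_{S_0}.$$

The statistic $Z$ is sufficient for this family. Under $\tilde{\mathbf P}_S$ it has the same law as

$$e\mapsto T\int_Qf_{S_0}\,e\cdot\sigma^{-1}(\mathrm dY-S_0\,\mathrm dy)$$

in $\mathcal G_T(f_{S_0})$, and this process determines $Y$. The family $(\tilde{\mathbf P}_S)$ is therefore exactly equivalent to $\mathcal G_T(f_{S_0})$. It suffices to show that $\|\tilde{\mathbf P}_S-\mathbf P_S\|_{\rm TV}\to0$ uniformly.

By Girsanov's theorem, under $\mathbf P_S$,

$$\log\frac{\mathrm d\tilde{\mathbf P}_S}{\mathrm d\mathbf P_S}=\int_0^T\big(\psi_t(h)-h(X_t)\big)\cdot\mathrm dW_t+\sum_{k=0}^n\sqrt{\tau_k}\,\xi_k(v_k)-\frac{\Lambda_T}2, \tag{18}$$

where

$$\Lambda_T=\int_0^T|\psi_t(h)-h(X_t)|^2\,\mathrm dt+\sum_{k=0}^n\tau_k\|v_k\|^2.$$

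Suppose that $\Lambda_T\to0$ in $\mathbf P_S$-probability, uniformly. Then so does (18), by Lenglart's inequality for the integral and the conditional Chebyshev inequality for the sum. Consequently,

$$\|\tilde{\mathbf P}_S-\mathbf P_S\|_{\rm TV}=\mathbf E_S\big(1-\mathrm d\tilde{\mathbf P}_S/\mathrm d\mathbf P_S\big)_+\to0.$$

The remaining steps prove this convergence of $\Lambda_T$.

*Step 2: approximation.* The function $h$ vanishes outside $Q$ and is bounded in $C^\beta(\mathbf R^d)$, so its periodization is also bounded in $C^\beta$. For $1\le k\le n$, Jackson's theorem and (6) give

$$\|h-\Pi_kh\|\le C\min(r_T,m_k^{-\beta})\le Cr_T^{1-s/\beta}m_k^{-s}\le CT^{-\eta}m_k^{-s}.$$

By (13) and the maximality of $n$, we also have $\tau_n\|h\|^2\le CT^\eta(1+T\gamma_T^2)r_T^2\le CT^{-\eta}$. Together these yield

$$\tau_{k-1}\|h-\Pi_kh\|^2\le CT^{-\eta},\qquad1\le k\le n+1. \tag{19}$$

*Step 3: the observed information.* Let $\Omega_T$ be the event that, for all $1\le k\le j\le n$ and all $v\in V_j$,

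$$\bigg|\frac1{\tau_k}\int_{I_k}|v(X_t)|^2\,\mathrm dt-\|v\|^2\bigg|\le\frac1{8n^3}\sqrt{\frac{\tau_j}{\tau_k}}\,\|v\|^2. \tag{20}$$

Let $K_j$ be the product de la Vallée Poussin kernel that reproduces trigonometric polynomials of degree $2m_j$. Its degree is at most $4m_j$, and it satisfies $\|K_j\|_1\le C$ and $\|K_j\|_\infty\le Cm_j^d$. For $F_y=K_j(\cdot-y)\chi_Q$ we thus have

$$\|F_y\|_1\le C,\qquad\|F_y\|_q\le Cm_j^{2s}\le CT^{-\eta}\tau_j.$$

Put

$$R_{jk}(y)=\frac1{\tau_k}\int_{I_k}F_y(X_t)\,\mathrm dt-\vartheta_S(F_y).$$

The kernel reproduces $|v|^2$ for $v\in V_j$, so

$$\frac1{\tau_k}\int_{I_k}|v(X_t)|^2\,\mathrm dt-\int_Q|v|^2f_S=\int_Q|v(y)|^2R_{jk}(y)\,\mathrm dy.$$

Hence the left side of (20) is at most $C(\|R_{jk}\|_\infty+\gamma_T)\|v\|^2$.

The function $R_{jk}$ is a trigonometric polynomial of degree at most $4m_j$. Nikolskii's inequality gives $\|R_{jk}\|_\infty\le Cm_j^{d/p}\|R_{jk}\|_p$. Choose $p\ge2$ with $d/(2sp)\le\eta/4$. By Lemma 1,

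$$\mathbf E_S\|R_{jk}\|_\infty\le Cm_j^{d/p}\,T^{-\eta/2}\sqrt{\tau_j/\tau_k}\le CT^{-\eta/4}\sqrt{\tau_j/\tau_k}.$$

By (14), $\gamma_T\le T^{-\eta/2}\sqrt{\tau_j/\tau_k}$. Markov's inequality and a union bound over $j,k$ now give

$$\mathbf P_S(\Omega_T^c)\le Cn^5T^{-\eta/4}\to0.$$

*Step 4: the size of the compensation.* On $\Omega_T$ we have $J_k=I_k$ for every $k\ge1$, and Lemma 3 gives

$$\|(A_k-\mathrm I)\Pi_j\|\le\frac1{4n^2}\sqrt{\frac{\tau_j}{\tau_k}},\qquad j\ge k.$$

Introduce the seminorm

$$\mathsf N(v)=\sum_{j=1}^n\sqrt{\tau_j}\,\|(\Pi_j-\Pi_{j+1})v\|.$$

For $v\in V_k$,

$$\sqrt{\tau_k}\,\|(A_k-\mathrm I)v\|\le\frac{\mathsf N(v)}{4n^2},\qquad\mathsf N(v)\le n\sqrt{\tau_k}\,\|v\|. \tag{21}$$

Apply the second inequality to $(A_k-\mathrm I)g_k$ and the first to $g_k$. This gives

$$\sqrt{\tau_k}\,\|v_k\|+\mathsf N(g_{k+1})=\mathsf N(A_kg_k)\le\Big(1+\frac1{4n}\Big)\mathsf N(g_k).$$

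By (19), $\mathsf N(g_1)\le CnT^{-\eta/2}$ and $\tau_0\|v_0\|^2\le CT^{-\eta}$. Therefore

$$\max_k\mathsf N(g_k)\le CnT^{-\eta/2},\qquad\sum_{k=0}^n\tau_k\|v_k\|^2\le Cn^3T^{-\eta}. \tag{22}$$

Next,

$$g_{k+1}-\Pi_{k+1}h=\Pi_{k+1}\big[(A_k-\mathrm I)g_k+(g_k-\Pi_kh)\big].$$

Since the $\tau_k$ decrease, (21) and (22) imply

$$\sqrt{\tau_k}\,\|g_k-\Pi_kh\|\le\sum_{l<k}\sqrt{\tau_l}\,\|(A_l-\mathrm I)g_l\|\le CT^{-\eta/2}.$$

Inequality (20) holds simultaneously for all $v\in V_k$, so it applies to $g_k-\Pi_kh$. We conclude that, on $\Omega_T$,

$$\Lambda_T\le Cn^3T^{-\eta}+\int_{I_0}|h(X_t)|^2\,\mathrm dt+2\sum_{k=1}^n\int_{I_k}|(h-\Pi_kh)(X_t)|^2\,\mathrm dt.$$

The interval $[0,1]\subset I_0$ contributes at most $Cr_T^2$. For $t\ge1$, the density of $X_t$ is bounded on $Q$ by (4). By (19), the remaining integrals have total expectation at most $CnT^{-\eta}$. Thus $\Lambda_T\to0$ in probability, with the required uniformity. $\square$

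**Remark 2.** One of the two kernels draws the $\xi_k$ and computes (17). The other draws a path from its conditional law given $Z$ under $\mathbf P_{S_0}$. The sample spaces are standard Borel, so both kernels can be chosen jointly measurable in the initial point.

## 5. Global equivalence

### 5.1. Preliminary moment estimators

Let $m=2^J$ be within a factor of two of $T^{1/(2\beta+d)}$, and put

$$r_T^0=m^{-\beta},\qquad\gamma_T^0=\max(m^{-\beta-1},T^{-1/2}),\qquad c_0=\tfrac14\inf_{S\in\Sigma}\inf_Qf_S.$$

Then

$$\sqrt T\,r^0_T\gamma^0_T\le C\max\big(m^{d/2-1-\beta},m^{-\beta}\big). \tag{23}$$

Under (3), the right side decays as a power of $T$.

**Lemma 4.** *Let $\beta>0$. There are estimators $\tilde S$ in $\mathcal E_T$ and $\check S$ in $\mathcal G_T(c_0)$, each taking finitely many values in $\Sigma$, such that for every $\varepsilon>0$ and for both $\bar S=\tilde S$ and $\bar S=\check S$,*

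$$\inf_{S\in\Sigma}\mathbf P_S\big\{S\in U(\bar S,T^\varepsilon r^0_T,T^\varepsilon\gamma^0_T)\big\}\to1.$$

**Proof.** Let $[g]_j$ be the function obtained by averaging $g$ over the dyadic subcubes of $Q$ of side $2^{-j}$. For $\alpha>0$ and large $m$,

$$\|g\|_\infty\le C_\alpha\big(\|[g]_J\|_\infty+m^{-\alpha}\|g\|_{C^\alpha(Q)}\big). \tag{24}$$

Indeed, a polynomial of degree less than $\lceil\alpha\rceil$ is determined by its averages over the cubes of a block with $\lceil\alpha\rceil$ cubes on each side. Taylor's formula on such blocks and equivalence of norms give (24).

By (6) and the Arzelà–Ascoli theorem, there is a finite set $\Sigma_T\subset\Sigma$ that is $T^{-1}$-dense for the distance $\|S-S'\|_\infty+\|f_S-f_{S'}\|_\infty$.

For the dyadic cubes $D$ of side $1/m$, form the empirical moments

$$a_D=\frac{m^d}T\int_0^T\chi_D(X_t)\,\mathrm dt,\qquad b_D=\frac{m^d}T\int_0^T\chi_D(X_t)\,\mathrm dX_t.$$

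Let $\tilde S$ minimize, over $S'\in\Sigma_T$,

$$\max_D\bigg\{\frac1{\gamma_T^0}\Big|a_D-m^d\int_Df_{S'}\Big|+\frac1{r^0_T}\Big|b_D-m^d\int_DS'f_{S'}\Big|\bigg\}.$$

Apply Lemma 1, with $q$ close to $\max(1,d/2)$, to $m^d\chi_D$ and to the coordinates of $m^d\chi_DS$. The errors in $a_D$ and in the drift part of $b_D$ are $O(T^{\varepsilon/2}\gamma_T^0)$ in every $L^p$. By the Burkholder–Davis–Gundy inequality and the bound for $a_D$, the martingale part of $b_D$ is $O(\sqrt{m^d/T})=O(r_T^0)$ in every $L^p$. Note also that $\gamma_T^0\le Cr_T^0$.

A union bound with $p$ large shows that the criterion is at most $T^\varepsilon$, at both $S$ and $\tilde S$, with probability tending to one uniformly. Apply (24) to $f_{\tilde S}-f_S$ with $\alpha$ close to $\beta+1$, and to $\tilde Sf_{\tilde S}-Sf_S$ with $\alpha=\beta$. The densities are bounded below on $Q$ and $\varepsilon$ is arbitrary, so the assertion for $\tilde S$ follows.

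In the Gaussian experiment, let $\check S$ minimize over $S'\in\Sigma_T$

$$\max_D|D|^{-1/2}\Big|\int_D(\mathrm dY-S'\,\mathrm dy)\Big|,$$

where $D$ now runs over all dyadic cubes of side at least $1/m$. By the Gaussian tail bound, with probability tending to one, $g=\check S-S$ satisfies

$$\|[g]_j\|_\infty\le T^{\varepsilon-1/2}2^{jd/2},\qquad0\le j\le J.$$

Then (24) gives $\|g\|_\infty\le CT^\varepsilon r_T^0$. To bound $\|g\|_*$, write a test function as

$$v=[v]_0+\sum_{j=1}^J\big([v]_j-[v]_{j-1}\big)+\big(v-[v]_J\big),$$

and use the Poincaré inequality $\|v-[v]_j\|_1\le C2^{-j}\|\nabla v\|_1$. We get

$$\|g\|_*\le C\sum_{j=0}^J2^{-j}\|[g]_j\|_\infty+Cm^{-1}\|g\|_\infty\le CT^{2\varepsilon}\gamma_T^0.$$

Lemma 2 completes the proof. $\square$

### 5.2. The global Gaussian experiment

Over the whole class $\Sigma$, the weight cannot be $f_S$ itself, because a white noise reveals its own intensity. We use a compound experiment, as Dalalyan and Reiß [4] did in dimension one.

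Write $Y^w$ for an observation (2) with weight $w$. Different observations are understood to have independent noises.

**Definition 2.** *The experiment $\mathcal G_T^*$ consists of observing $Y^{c_0}$, computing $\check S$ from it, and then observing $Y^{f_{\check S}-c_0}$.*

**Theorem 3.** *Let $d\ge1$ and $\beta>0$.*

(1) *With parameter set $\Sigma$, we have $\Delta(\mathcal E_T,\mathcal G_T^*)\to0$ if and only if $\beta>d/2-1$.*

(2) *Let $\beta>d/2-1$ and $\kappa>d/(4\beta+2d)$, and let $w$ be a weight. Then $\Delta(\mathcal E_T,\mathcal G_T(w))\to0$ with parameter set $\{S\in\Sigma:\|f_S-w\|_\infty\le T^{-\kappa}\}$, provided that this set is nonempty.*

**Proof.** The experiment $\mathcal G_T^*$ contains $Y^{c_0}$. Necessity in (1) therefore follows from Theorem 1 with $S_0=S_*$ and $w=c_0$.

For sufficiency we need two facts about (2).

(a) The pair $(Y^{w_1},Y^{w_2})$ is equivalent to $Y^{w_1+w_2}$, because the weighted mean is sufficient.

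(b) The invertible map

$$\mathrm dY\mapsto S_0\,\mathrm dy+\sqrt{w_1/w_2}\,(\mathrm dY-S_0\,\mathrm dy)$$

transforms $Y^{w_1}$ into an observation with the same noise as $Y^{w_2}$. The Kullback–Leibler divergence between the two is

$$\frac T2\int_Q(\sqrt{w_1}-\sqrt{w_2})^2|\sigma^{-1}(S-S_0)|^2.$$

For weights bounded below by $c_0$, the error in total variation is thus at most $C\sqrt T\|w_1-w_2\|_\infty\|S-S_0\|_\infty$.

Put $r_T=T^\varepsilon r_T^0$ and $\gamma_T=T^\varepsilon\gamma_T^0$. By (23), these radii satisfy (13) if $\varepsilon$ is small.

We split the sample as in Nussbaum [11]. Let $X'$ and $X''$ be the two halves of the path, and compute $\tilde S$ from $X'$. With $\approx$ denoting asymptotic equivalence, we claim that

$$\begin{aligned}(X',X'')&\approx\big(X',\,Y^{f_{\tilde S}/2}\big)\\&\approx\big(X',\,Y^{c_0},\,Y^{f_{\tilde S}/2-c_0}\big)\\&\approx\big(X',\,Y^{c_0},\,Y^{f_{\check S}/2-c_0}\big)\\&\approx\big(Y^{f_{\check S}/2},\,Y^{c_0},\,Y^{f_{\check S}/2-c_0}\big)\\&\approx\big(Y^{c_0},\,Y^{f_{\check S}-c_0}\big).\end{aligned}$$

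In each line, the kernels in both directions act conditionally on the components that are kept.

For the first line, condition on $X'$ and apply Theorem 2 with time $T/2$, centre $\tilde S$ and initial point $X_{T/2}$. The true trend lies in the required neighbourhood with probability tending to one by Lemma 4, and $X_{T/2}$ is uniformly tight by (5). The kernels are measurable by Remark 2, since $\tilde S$ takes finitely many values.

The second and fifth lines are (a). The third is (b) with centre $\check S$, because $\|f_{\tilde S}-f_{\check S}\|_\infty\le2\gamma_T$ and $\|\check S-S\|_\infty\le r_T$ with probability tending to one. After this step $X'$ is independent of the other two components. The fourth line is then Theorem 2 applied to $X'$ with centre $\check S$. This proves (1).

For (2), use (b) with centre $\check S$ to replace the weight $f_{\check S}-c_0$ by $w-c_0$. Outside an event of vanishing probability, the error is at most $C\sqrt T\,r_T(\gamma_T+T^{-\kappa})$. Since $\sqrt T\,r_T\le CT^{\varepsilon+d/(4\beta+2d)}$, this tends to zero for small $\varepsilon$. Finally, apply (a). $\square$

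**Example 1.** Let $\sigma$ be the identity, and consider gradient trends on neighbourhoods of the size of the estimation error. For $d=2,3,4$, the critical indices in [5] are $1$, about $2.32$ and about $3.56$. By Theorems 1 and 2 and by (23), the exact values are $0$, $1/2$ and $1$.

**Example 2.** Consider the trends $S=S_*+v/f_{S_*}$ in $\Sigma$ with $\operatorname{div}v=0$. They all have invariant density $f_{S_*}$. Under (3), Theorem 3(2) shows that this whole model, without any localization, is asymptotically equivalent to the Gaussian shift $\mathcal G_T(f_{S_*})$.

**Remark 3.** The three theorems also hold for the stationary process. By (5), Girsanov's theorem and Pinsker's inequality, the invariant laws for $S$ and $S_0$ differ in total variation by at most $Ce^{-ct}+C\sqrt t\,\|S-S_0\|_\infty$, for every $t>0$. In Theorems 1 and 2 we may therefore give $X_0$ the density $f_{S_0}$ and condition on $X_0$. Lemma 4 extends by tightness, and the proof of Theorem 3 is unchanged.

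Discrete observations are not treated here. For the scalar case, see [4] and Genon-Catalot and Larédo [6].

## References

[1] Bogachev, V.I., Krylov, N.V., Röckner, M. and Shaposhnikov, S.V. (2015). *Fokker–Planck–Kolmogorov Equations*. Providence: Amer. Math. Soc.

[2] Brown, L.D. and Low, M.G. (1996). Asymptotic equivalence of nonparametric regression and white noise. *Ann. Statist.* **24** 2384–2398.

[3] Brown, L.D. and Zhang, C.-H. (1998). Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. *Ann. Statist.* **26** 279–287.

[4] Dalalyan, A. and Reiß, M. (2006). Asymptotic statistical equivalence for scalar ergodic diffusions. *Probab. Theory Related Fields* **134** 248–282.

[5] Dalalyan, A. and Reiß, M. (2007). Asymptotic statistical equivalence for ergodic diffusions: the multidimensional case. *Probab. Theory Related Fields* **137** 25–47.

[6] Genon-Catalot, V. and Larédo, C. (2014). Asymptotic equivalence of nonparametric diffusion and Euler scheme experiments. *Ann. Statist.* **42** 1145–1165.

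[7] Hadad, V., Hirshberg, D.A., Zhan, R., Wager, S. and Athey, S. (2021). Confidence intervals for policy evaluation in adaptive experiments. *Proc. Natl. Acad. Sci. USA* **118**.

[8] Hairer, M. and Mattingly, J.C. (2011). Yet another look at Harris' ergodic theorem for Markov chains. In *Seminar on Stochastic Analysis, Random Fields and Applications VI* 109–117. Basel: Birkhäuser.

[9] Kutoyants, Yu.A. and Yoshida, N. (2007). Moment estimation for ergodic diffusion processes. *Bernoulli* **13** 933–951.

[10] Nickl, R. and Ray, K. (2020). Nonparametric statistical inference for drift vector fields of multi-dimensional diffusions. *Ann. Statist.* **48** 1383–1408.

[11] Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. *Ann. Statist.* **24** 2399–2430.

[12] Pardoux, E. and Veretennikov, A.Yu. (2001). On the Poisson equation and diffusion approximation. I. *Ann. Probab.* **29** 1061–1085.

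[13] Reiß, M. (2008). Asymptotic equivalence for nonparametric regression with multivariate and random design. *Ann. Statist.* **36** 1957–1982.

[14] Strauch, C. (2015). Sharp adaptive drift estimation for ergodic diffusions: the multivariate case. *Stochastic Process. Appl.* **125** 2562–2602.
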